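\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cF}{\mathcal F}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\He}{\mathsf H}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\one}{\mathbf 1}

\title{\textbf{Le Cam's Equation without Boundedness:\\
Exact Minimax Rates over All Convex Density Classes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider density estimation over an arbitrary convex class. Shrotriya and
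Neykov proved that local entropy gives the exact minimax rate when the densities
are bounded from above and below. We remove both bounds. For every convex class
and every sample size $n$, the minimax Kullback--Leibler (KL) risk equals, up to
absolute constants, the solution of Le Cam's equation for the local KL entropy.
We also determine when the classical Hellinger form of the equation can be
trusted. It gives the exact rate, in both Hellinger and KL loss, for every
convex class on which its solution decays at a polynomial rate. In general it is
false. If its solution is $r\ge 1/n$, the squared Hellinger risk lies between
$\sqrt{r/n}$ and $r$ up to constants, and neither end can be improved. The
proofs use convexity in place of any comparison between the two divergences.
\end{abstract}

\section{Introduction}

The accuracy with which a density can be estimated from $n$ observations is
commonly read off from Le Cam's equation
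\[
  \log N(\varepsilon)\asymp n\varepsilon^2 .
\]
Here $N(\varepsilon)$ is a Hellinger covering number of the class, and
$\varepsilon^2$ is the predicted risk. Shrotriya and Neykov \cite{SN} turned
this rule into a theorem for convex classes of densities with values in
$[\alpha,\beta]\subset(0,\infty)$, by using local $L_2$ entropy. On such classes
the squared $L_2$, squared Hellinger and KL losses are equivalent, so their
theorem holds for all three. Its constants depend on $\alpha$ and $\beta$. For
the $L_2$ loss alone, it suffices that one member of the class be bounded below.

We show that convexity is the only assumption needed, provided that both the
risk and the entropy are measured in KL divergence. The setting is as follows.

\begin{definition}[Losses and risks]
Let $\cF$ be a nonempty set of probability densities on a $\sigma$-finite
measure space $(\mathcal X,\mu)$. For $\ell\in\{\KL,\He\}$, the loss $\ell(f,g)$
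is, respectively,
\[
  D(f\|g)=\int f\log\frac fg
  \qquad\text{or}\qquad
  H^2(f,g)=\int(\sqrt f-\sqrt g)^2 .
\]
The minimax risk of a set $S$ of densities is
$R_n^\ell(S)=\inf_{\hat f}\sup_{f\in S}\EE_f\,\ell(f,\hat f)$. The infimum is
over jointly measurable density estimators based on $X_1,\dots,X_n$ i.i.d.\ from
$f$. We write $R_n^\ell=R_n^\ell(\cF)$.
\end{definition}

\begin{definition}[Local entropy and critical radius]
For a density $g$, let $B^\ell(g,r)=\{f\in\cF:\ell(f,g)\le r\}$. An $r$-cover of
$S\subset\cF$ is a nonempty set of densities $g_i$, not necessarily in $\cF$,
with $S\subset\bigcup_iB^\ell(g_i,r)$. Let $N^\ell(r,S)$ be the least size of
such a cover. For real $r,m>0$ define
\[
  h^\ell(r)=\sup_g\log N^\ell\big(r/2,B^\ell(g,r)\big),
  \qquad
  r_m^\ell=\sup\{r>0: mr\le h^\ell(r)\},
\]
where $g$ ranges over all densities and $\sup\varnothing=0$.
\end{definition}

Radii are on the scale of the loss, so $r$ plays the role of $\varepsilon^2$.

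\begin{center}
\fbox{\parbox{0.9\textwidth}{\textbf{Core problem:} \emph{Assume only that
$\cF$ is convex. Does the critical radius $r_n^\ell$ give the minimax risk
$R_n^\ell$ up to absolute constants?}}}
\end{center}

For the KL loss the answer is yes. Our main result
(Theorem~\ref{thm:main}) is that, for every convex class and every $n\ge1$,
\begin{equation}\label{eq:main}
  R_n^\KL\asymp r_n^\KL .
\end{equation}
For the Hellinger loss we prove (Theorems~\ref{thm:chain} and \ref{thm:gap})
\begin{equation}\label{eq:intro-chain}
  r_n^\He\wedge\sqrt{r_n^\He/n}\;\lesssim\;R_n^\He\;\lesssim\;r_n^\He
  \;\lesssim\;R_n^\KL\;\lesssim\;\sum_{j\ge0}R^\He_{2^jn}.
\end{equation}
When the rate is polynomial, the sum is of the order of its first term. The
answer is then yes for the Hellinger loss as well, and the two risks have the
same order. In general the answer is no, because the first inequality in
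\eqref{eq:intro-chain} can be attained.

\begin{remark}
Statement \eqref{eq:main} contains the main theorem of \cite{SN}
(Example~\ref{ex:bounded}). The choice of loss matters: with no lower bound on
the densities, the $L_2$ equation can give the wrong exponent
(Example~\ref{ex:l2}).
\end{remark}

\subsection{Relevant Literature}

\noindent\underline{\textbf{Classical work}}
\smallskip

Le Cam \cite{LC} and Birg\'e \cite{B83,B86,B06} bounded the Hellinger risk from
above by local entropy, using tests between balls. Yang and Barron \cite{YB}
bounded the KL risk by global KL entropy, using the progressive mixture
\cite{Bar,Cat,Yang}. Their lower bounds match when the class is rich enough and
its KL and metric entropies are comparable. Haussler and Opper \cite{HO} related
the exponent of the rate to Hellinger entropy under an integrability condition.
Comparisons of the two divergences under conditions on density ratios appear in
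\cite{WS,BM,Kaji}. See \cite[Chapter~32]{PW} for a survey.

\medskip\noindent\underline{\textbf{Comparison to our work}}
\smallskip

The general exact characterizations that we know of rest on a comparison
$D\lesssim H^2$, which lets Fano's inequality meet the Le Cam--Birg\'e bound.
The paper \cite{SN} obtains this comparison from boundedness, and notes that the
optimality of the classical Hellinger bounds is unclear. In our setting the
comparison is unavailable: two members of $\cF$ can be arbitrarily close in
Hellinger distance and have infinite KL divergence. We take two ideas from
\cite{SN} and its precursor \cite{Ney}. These are localization in stages, and
the use of convexity to shrink a ball towards one of its points. The further
ingredients are a regularity lemma for KL entropy, a conversion of estimators
into KL covers, and lower bounds that average independent draws from a prior.

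\medskip\noindent\underline{\textbf{Recent work}}
\smallskip

A later version of \cite{SN} treats star-shaped classes, and Liu and Neykov
\cite{LN} add adversarial contamination. Both keep the boundedness assumptions.
Jia, Polyanskiy and Wu \cite{JPW} characterize the KL and Hellinger risks of
certain Gaussian mixtures by proving $D\asymp H^2$ for them; see also \cite{HM}.

The closest work without ratio conditions is that of Compton, Lugosi, Mourtada,
Qian and Zhivotovskiy \cite{CLMQZ}. For the convex hull of $k$ arbitrary
densities they obtain the worst-case optimal KL rate $k/n$, along with sharp
deviation bounds. They localize with a Hellinger estimator and then aggregate
over a local KL cover, which is also the pattern of each of our stages. Their
covers come from a theorem on finite-dimensional convex sets. Our result has no
restriction on dimension and gives a matching lower bound for each individual
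class, but it concerns expected risk only.

Our lower bound passes through a fractional cover, a notion used for lower
bounds in \cite{CFH}. For nonconvex classes it is well known that entropy can
overstate the difficulty of estimation, for instance because a small part of the
mass identifies the distribution. See \cite{LB} for impossibility results built
from components of small mass. Our Hellinger counterexample shows how much of
this effect survives taking convex hulls.

\subsection{Notation}

The symbols $\lesssim,\gtrsim,\asymp$ hide absolute constants unless we say
otherwise. We write $\wedge,\vee$ for minimum and maximum, and
$\log_+=0\vee\log$. Integrals are with respect to $\mu$, and $0/0=0$. The radius
of $S$ is $\rad^\ell(S)=\inf_g\sup_{f\in S}\ell(f,g)$. We omit $\ell$ when it is
clear.

A \emph{prior} $\pi$ is always finitely supported. Given $\pi$, let $f\sim\pi$
and let $X_1,X_2,\dots$ be i.i.d.\ from $f$. We write $\bar f$ for the prior
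mean, $q_k$ for the posterior mean given $X^k=(X_1,\dots,X_k)$, and
$b_k(\pi)=\EE D(f\|q_k)$ for the Bayes KL risk. On samples of zero likelihood,
posterior weights are taken to be the prior weights.

\subsection{Organization}

Section~\ref{sec:bounds} states the geometric lemmas, the lower and upper bounds
that give \eqref{eq:main}, and the Hellinger results. Section~\ref{sec:examples}
contains examples, and Section~\ref{sec:discussion} lists what remains open. The
proofs are in the appendices.

\section{Minimax Lower and Upper Bounds}\label{sec:bounds}

We start with a substitute for the triangle inequality. It says that mixing in a
little of a Hellinger-close density changes little, even in KL loss.

\begin{lemma}[Smoothing]\label{lem:smooth}
Let $f,f_0$ be densities, $0<\lambda\le1/2$, and
$f_\lambda=(1-\lambda)f+\lambda f_0$. For both losses and every integrable
$u\ge0$ with $\int u>0$,
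\[
  \ell\Big(f,\,u\big/\!\textstyle\int u\Big)\le
  8\,\ell(f_\lambda,u)+\omega(\lambda)H^2(f,f_0),
  \qquad \omega(\lambda)=\lambda\big(8+2\log(1/\lambda)\big).
\]
(The losses are extended to unnormalized functions in
Appendix~\ref{app:elem}.)
\end{lemma}

In $L_2$, contracting a ball by a factor $t$ scales all distances alike. A
divergence may instead scale like $t$ in some directions and like $t^2$ in
others. The next two lemmas replace the monotonicity of local entropy used in
\cite{SN}. Throughout, $\kappa=128000$.

\begin{lemma}[Shrinking]\label{lem:shrink}
Let $\cF$ be convex. For both losses, all $r>0$ and all $0<t\le1$,
\[
  h(r)\le\sup_{g}\log N\big(4t^2r/\kappa,\;B(g,tr)\big).
\]
\end{lemma}

\begin{lemma}[Regularity of the critical radius]\label{lem:reg}
Let $\cF$ be convex. For both losses and all real $0<m\le n$:
\begin{enumerate}
\item[(i)] $r_n\le r_m\le\kappa(n/m)^2r_n$;
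\item[(ii)] if $h(r')>0$ and $0<\rho\le r'$, then $h(r)>0$ for some
  $r\in[\rho,\kappa\rho]$;
\item[(iii)] $\rad(\cF)\wedge\frac{\log2}{\kappa n}\le r_n\le2\rad(\cF)$.
\end{enumerate}
\end{lemma}

\subsection{Minimax Lower Bound}

A large KL covering number does not directly supply a well separated subset for
Fano's inequality. We argue in the other direction. A good estimator, run on
data from the center of a ball, is a random density that covers each member of
the ball with a controlled probability. We show that boundedly many independent
copies, slightly smoothed, cover all members at once.

\begin{lemma}[From estimators to covers]\label{lem:cover}
There is an absolute constant $C_0\ge1$ with the following property. If
$S\subset B^\KL(g,r)$ is finite and $R_n^\KL(S)<r/32$, then
$\log N^\KL(r/4,S)\le4nr+C_0$.
\end{lemma}

The bound does not depend on $|S|$, and no convexity is needed. It leads to a
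prior for which $n$ observations reduce the Bayes risk by only a constant
factor.

\begin{theorem}[Minimax lower bound]\label{thm:lower}
Let $\cF$ be convex and $0<\rho<r_n^\KL$. There are a number $r\gtrsim\rho$ and
a prior $\pi$ on $\cF$ with $b_0(\pi)\le r$ and $b_n(\pi)\ge r/40$. In
particular, $R_n^\KL\gtrsim r_n^\KL$.
\end{theorem}

\subsection{Upper Bound}

The estimator takes as input a number $\rho<\infty$ such that
\begin{equation}\label{eq:hyp}
  \rho\ge1/n\qquad\text{and}\qquad
  r_m^\KL\le(n/m)^2\rho\quad\text{for all }0<m\le n .
\end{equation}
For convex $\cF$, Lemma~\ref{lem:reg} allows $\rho=\kappa r_n^\KL\vee1/n$. We
have no way to certify from the data that $f$ lies in a given small KL ball.
Each stage therefore uses balls of all radii around the current estimate, and
contracts the risk in expectation. All balls and covers below are in KL.

\medskip\noindent
\textbf{Construction of the multistage progressive mixture $\nu^*$.}
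\begin{description}
\item[Step 1. Initialize.] Choose a density $g_0$ with
$A=\sup_{f\in\cF}D(f\|g_0)<\infty$, and an integer $L\ge1$ with
$8^{-L}A\le\rho$. Set $g=g_0$. For $k=L,L-1,\dots,1$, run Steps 2--4 with
\[
  n_k=\lceil n2^{-k}\rceil,\qquad \rho_k=48^2\,4^k\rho .
\]
\item[Step 2. Build a dictionary.] Let $J\ge0$ be the least integer with
$B(g,2^J\rho_k)=\cF$. For $0\le j\le J$, let $G_j$ be a smallest $\rho_k$-cover
of $B(g,2^j\rho_k)$. On the disjoint union $G$ of the $G_j$, put the probability
weights $w_u\propto2^{-j-1}/|G_j|$ for $u\in G_j$.
\item[Step 3. Aggregate.] Take $n_k-1$ unused observations. Let $w^{(i)}$ be the
posterior weights on $G$ after the first $i$ of them, and let
$\hat w=n_k^{-1}\sum_{i=0}^{n_k-1}w^{(i)}$.
\item[Step 4. Round and update.] With $T=\lceil|G|/\rho_k\rceil$, replace $g$ by
the mixture of the $u\in G$ with weights proportional to
$\lfloor T\hat w_u\rfloor+1$.
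\end{description}
The output $\nu^*$ is the final $g$. Because of the rounding, each stage has
finitely many possible outputs, so $\nu^*$ is measurable. We make no claim of
computational efficiency.

\begin{theorem}[Upper bound for the multistage progressive mixture]
\label{thm:upper}
Let $\cF$ be any class, convex or not, and let $\rho$ satisfy \eqref{eq:hyp}.
Then $\nu^*$ is well defined, uses at most $n$ observations, and satisfies
$\sup_{f\in\cF}\EE_fD(f\|\nu^*)\lesssim\rho$.
\end{theorem}

\begin{theorem}[Minimax rate]\label{thm:main}
There are absolute constants $c,C>0$ such that, for every convex class of
densities and every $n\ge1$,
\[
  c\,r_n^\KL\le R_n^\KL\le C\,r_n^\KL .
\]
In particular, the risk is infinite exactly when the critical radius is.
\end{theorem}

\begin{remark}[Convexity cannot be dropped]
Let $n\ge4$ and $\eta=2/n$. Let $\cF$ consist of
$(1-\eta)\delta_0+\eta\delta_j$ for $j=1,\dots,M$. If $k$ of these lie in
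$B^\KL(g,r)$, the uniform prior on them gives $r\ge b_0=\eta\log k$. Hence
$h^\KL(r)\le nr/2$ and $r_n^\KL=0$. On the other hand, a sample of zeros carries
no information, so $R_n^\KL\ge(1-\eta)^n\eta\log M$. This is unbounded in $M$.
\end{remark}

\subsection{Hellinger Loss}

We now use convexity in a second way. The average of $2K$ independent draws from
a prior belongs to $\cF$. A sample of size $n$ from this average contains only
about $n/(2K)$ observations from each draw.

\begin{lemma}[Mixing]\label{lem:mix}
Let $\pi$ be a prior on a convex class $\cF$. Let $k\ge0$ and $K\ge1$ be
integers with $n\le K(k+1)$. Given $X^k$, draw $\tilde f$ from the posterior,
independently of $f$. Then
\begin{align}
  \EE\int\frac{(f-\tilde f)^2}{f+\tilde f+4K\bar f}&\le16R_n^\He,
  \label{eq:mixH}\\
  \EE\int f\log_+\frac{f}{e(q_k+2K\bar f)}&\le2R_n^\KL .
  \label{eq:mixKL}
\end{align}
\end{lemma}

Summing \eqref{eq:mixH} over dyadic $K$ produces the logarithm that separates KL
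from Hellinger loss. Summing \eqref{eq:mixKL} over $k$ bounds the mutual
information on a Hellinger ball, whatever its KL radius.

\begin{theorem}[Comparison of risks]\label{thm:chain}
For every convex class and every $n\ge1$,
\[
  R_n^\He\lesssim r_n^\He\lesssim R_n^\KL\lesssim\sum_{j\ge0}R^\He_{2^jn}.
\]
\end{theorem}

The first inequality is the Le Cam--Birg\'e bound, adapted to our definitions.
The other two close the chain in the following case.

\begin{corollary}[The Hellinger equation at polynomial rates]\label{cor:poly}
Let $\cF$ be convex. Let $\psi_n>0$, with $n^a\psi_n$ nonincreasing for large
$n$ for some $a>0$. If one of the sequences $R_n^\He$, $r_n^\He$, $R_n^\KL$,
$r_n^\KL$ is $O(\psi_n)$, then all four are. If one of them has exact order
$\psi_n$, then all four do. The constants depend only on $a$ and on the
constants in the hypothesis.
\end{corollary}

Some condition on the decay is necessary. The next theorem gives the largest
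possible error of the Hellinger equation.

\begin{theorem}[Sharp failure of the Hellinger equation]\label{thm:gap}
\leavevmode
\begin{enumerate}
\item[(i)] For every convex class and every $n\ge1$,
  $R_n^\He\gtrsim r_n^\He\wedge\sqrt{r_n^\He/n}$.
\item[(ii)] For every $n\ge2$ and $a\in[1/n,1/2]$ there is a convex class on a
  finite set with $a/4\le r_n^\He\le8a$ and $R_n^\He\le4\sqrt{a/n}$.
\item[(iii)] There is one convex class on a countable set such that
  $0<r_n^\He\to0$ and $R_n^\He\lesssim(r_n^\He)^2$ for all large $n$.
\end{enumerate}
\end{theorem}

\section{Examples}\label{sec:examples}

In this section, constants may depend on the parameters that define a class. We
write $\varepsilon^*$ for the critical radius of \cite{SN}. It is the supremum
of those $\varepsilon$ with
$n\varepsilon^2\le\log M^{\mathsf{loc}}(\varepsilon,c)$. Here $c$ is a large
constant, and $M^{\mathsf{loc}}(\varepsilon,c)$ is the largest size of an
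$\varepsilon/c$-packing of an $L_2$ ball of radius $\varepsilon$ in $\cF$.

\begin{example}[Bounded densities]\label{ex:bounded}
Let $\cF$ be convex, with all densities valued in
$[\alpha,\beta]\subset(0,\infty)$. Then $R_n^\KL$ has the order of the squared
$L_2$ risk, and $r_n^\KL\asymp\varepsilon^{*2}$. So Theorem~\ref{thm:main}
recovers the minimax rate of \cite{SN}.
\end{example}

\begin{example}[Le Cam's original equation]\label{ex:global}
Let $\cF$ be convex, with global entropy
$\log N^\He(r,\cF)\asymp r^{-1/\gamma}$ as $r\to0$, for some $\gamma>0$. Then,
with no further condition,
\[
  R_n^\He\asymp R_n^\KL\asymp n^{-\gamma/(1+\gamma)}
  \qquad\text{as }n\to\infty .
\]
\end{example}

\begin{example}[Bounded variation]\label{ex:bv}
Let $\cF$ be the densities on $[0,1]$ whose supremum and total variation are at
most $\zeta\ge3$. Then $R_n^\He\asymp R_n^\KL\asymp n^{-1/2}$. The squared $L_2$
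rate is $n^{-2/3}$ \cite{SN}, so having one member bounded below does not make
the losses interchangeable. Discrepancies of this kind go back to \cite{B86}.
\end{example}

\begin{example}[Mixtures]\label{ex:mix}
Let $\cF$ consist of the mixtures of any kernel over any convex set of mixing
laws. If $R_n^\He=O((\log n)^b/n)$, then $R_n^\KL=O((\log n)^b/n)$ with the same
$b$. This includes Gaussian mixtures with $\sigma$-subgaussian mixing laws for
$\sigma>1$, where the comparison $D\lesssim H^2$ fails \cite{JPW}. For the
convex hull of $k$ arbitrary densities, the Hellinger entropy bound of
\cite{CLMQZ} gives $R_n^\KL\lesssim\log(1+k/n)$ with an absolute constant. This
recovers their bound in expectation without using ratio covers.
\end{example}

\begin{example}[The $L_2$ equation needs a lower bound]\label{ex:l2}
Let $I_k=(2^{-k},2^{1-k}]$. Let $\cF$ be the densities on $(0,1]$ that are
constant on $I_1$ and, for each $k\ge2$, are constant on each of $8^k$ equal
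cells of $I_k$ with values in $[0,2^{-k}]$. This class is convex and bounded by
$2$. It has $\varepsilon^{*2}\gtrsim n^{-1/2}$, but its squared $L_2$ risk is
$O(n^{-3/5})$.
\end{example}

\section{Discussion}\label{sec:discussion}

Over convex classes, Le Cam's equation is exact in KL loss with no further
hypothesis. Its Hellinger form is exact at polynomial rates, and
Theorem~\ref{thm:gap} describes its worst error otherwise.

We do not have an exact formula for the Hellinger risk of every convex class, or
for the $L_2$ risk when no density is bounded below. Theorem~\ref{thm:gap} and
Example~\ref{ex:l2} show that the corresponding entropy equations are not such
formulas. We have also not treated contamination, adaptation to the true
density, or efficient computation. Deviation bounds in KL loss would need extra
terms, as they already do for finite dictionaries \cite{CLMQZ}.

\appendix
\section{Preliminary}

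\subsection{Elementary inequalities}\label{app:elem}

For $a,b\ge0$ let $d(a,b)=a\log(a/b)-a+b$, with $d(0,b)=b$ and $d(a,0)=\infty$
for $a>0$. For integrable $u,v\ge0$ put $D(u\|v)=\int d(u,v)$ and
$H^2(u,v)=\int(\sqrt u-\sqrt v)^2$. Both are jointly convex. Both are lower
semicontinuous in $L_1$, by Fatou's lemma. We have
\begin{gather}
  \frac{(a-b)^2}{2(a+b)}\le(\sqrt a-\sqrt b)^2\le\frac{(a-b)^2}{a+b},
  \label{eq:tri}\\
  (\sqrt a-\sqrt b)^2\le d(a,b)\le
  \big(2+\log_+(a/b)\big)(\sqrt a-\sqrt b)^2 .\label{eq:dh}
\end{gather}
The second line is standard \cite[Lemma~5]{BM}. To check it, set
$y=\sqrt{a/b}$. The lower bound follows from $\log y\ge1-1/y$. The upper bound
follows from $\log y\le(y^2-1)/(2y)$ for $y\ge1$, and from
$\log y\le(y-1)-(y-1)^2/2$ for $y\le1$.

Since $H^2\le D$ and Hellinger balls are convex, for either loss
\begin{equation}\label{eq:diam}
  H^2(u,v)\le4r\quad\text{if $u,v$ are mixtures of members of one ball }
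  B^\ell(g,r).
\end{equation}
For a finitely valued random variable $a\ge0$, expansion gives
\begin{equation}\label{eq:comp}
  \EE\,d(a,b)=\EE\,d(a,\EE a)+d(\EE a,b).
\end{equation}
We also use the Donsker--Varadhan inequality
\begin{equation}\label{eq:dv}
  \int f\varphi\le D(f\|q)+\log\int qe^{\varphi},
\end{equation}
and the Varshamov--Gilbert bound: $\{\pm1\}^p$ contains at least $e^{p/8}$
points at pairwise Hamming distance greater than $p/4$.

\subsection{Covering numbers}

Covering a ball by balls of half the radius, and repeating, gives
\begin{equation}\label{eq:iterate}
  \log N\big(\rho,B(g,r)\big)\le\sum_{j\ge0:\,2^{-j}r>\rho}h(2^{-j}r).
\end{equation}
Since $h(s)<ms$ for $s>r_m$, it follows that
\begin{equation}\label{eq:2mr}
  \log N\big(\rho,B(g,r)\big)\le2mr
  \qquad\text{whenever }\rho>0\text{ and }\rho\ge r_m .
\end{equation}
Call a set \emph{$s$-separated} if $H^2>s$ for each pair of its members. A
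maximal $s$-separated subset of $S$ is a Hellinger $s$-cover of $S$. By
\eqref{eq:diam}, a $4s$-separated subset has at most $N^\He(s,S)$ members.

\subsection{Bayes risks and radii}

By \eqref{eq:comp}, $q_k$ minimizes the Bayes KL risk among all estimators,
including randomized ones. Also $b_k(\pi)=I(f;X_{k+1}\mid X^k)$, so that
$I(f;X^n)=\sum_{k<n}b_k(\pi)$. For finite $S$, the minimax theorem gives
\begin{equation}\label{eq:minimax}
  R_n^\KL(S)=\sup_{\pi\text{ on }S}b_n(\pi).
\end{equation}
Here one applies it to estimators of finite risk. This loses nothing, because
any estimator can be mixed with an arbitrarily small multiple of the average of
$S$.

The next lemma is the redundancy--capacity theorem \cite{Kem,Hau}. We include
its short proof.

\begin{lemma}\label{lem:cap}
For any nonempty $S$, $\rad^\KL(S)=\sup_{\pi\text{ on }S}b_0(\pi)$. In
particular, $\rad^\KL(S)$ is the supremum of the radii of the finite subsets of
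$S$.
\end{lemma}

\begin{proof}
Call the supremum $C$. Clearly $C\le\rad(S)$, so assume $C<\infty$. Let
$\pi,\pi'$ be priors with means $g,g'$, and let $v=(1-\lambda)g+\lambda g'$. By
\eqref{eq:comp},
\[
  C\ge b_0\big((1-\lambda)\pi+\lambda\pi'\big)
  =(1-\lambda)\big[b_0(\pi)+D(g\|v)\big]+\lambda\big[b_0(\pi')+D(g'\|v)\big].
\]
Choose $\pi_k$ with $b_0(\pi_k)\to C$ and means $g_k$. The case $\lambda=1/2$
and Pinsker's inequality show that $g_k$ converges in $L_1$ to a density $g_*$.
Now take $\pi=\pi_k$ and $\pi'=\delta_f$ with $f\in S$, and let $k\to\infty$.
Lower semicontinuity gives $D(f\|(1-\lambda)g_*+\lambda f)\le C$. Letting
$\lambda\to0$ gives $D(f\|g_*)\le C$.
\end{proof}

\begin{lemma}\label{lem:rad}
For any class, $\rad^\KL(\cF)\le r^\KL_{1/4}$.
\end{lemma}

\begin{proof}
Let $S\subset\cF$ be finite with radius $a>0$, and note that $a\le\log|S|$. Fix
$r\in(a,4a/3)$, so that $S$ lies in a ball $B(g,r)$. The average of a smallest
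$r/2$-cover of that ball shows that $a\le r/2+h(r)$. Thus $h(r)>r/4$ and
$r_{1/4}>a$. Now apply Lemma~\ref{lem:cap}.
\end{proof}

\section{Proofs of Section~\ref{sec:bounds}}

\subsection{Proof of Lemma~\ref{lem:smooth}}

Write $\bar u=u/\int u$ and $\Delta=H^2(f,f_0)$. Convexity gives
$H^2(f,f_\lambda)\le\lambda\Delta$ and $H^2(f_0,f_\lambda)\le\Delta$.

For the Hellinger loss, $H(u,\bar u)=|(\int u)^{1/2}-1|\le H(f,u)$. Hence
\begin{equation}\label{eq:normalize}
  H^2(f,\bar u)\le4H^2(f,u),
\end{equation}
and the right side is at most $8H^2(f_\lambda,u)+8\lambda\Delta$.

For the KL loss, $D(f\|\bar u)\le D(f\|u)$ because $\log\int u\le\int u-1$. By
\eqref{eq:comp},
\[
  (1-\lambda)D(f\|u)\le
  D(f_\lambda\|u)+(1-\lambda)D(f\|f_\lambda)+\lambda D(f_0\|f_\lambda).
\]
Since $f\le2f_\lambda$ and $f_0\le f_\lambda/\lambda$, \eqref{eq:dh} gives
$D(f\|f_\lambda)\le3\lambda\Delta$ and
$D(f_0\|f_\lambda)\le(2+\log(1/\lambda))\Delta$. Divide by
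$1-\lambda\ge1/2$. \qed

\subsection{Proof of Lemma~\ref{lem:shrink}}

Let $B(g,r)$ be nonempty and fix a member $f_0$. Take $\lambda=10^{-3}$, so that
$\omega(\lambda)\le1/16$ and $4/\kappa=\lambda/32$. Put $z=(1-t)f_0$. For any
density $f$, define the density $Tf=z+tf_\lambda$. Convexity of $\cF$ and of
$\ell$ shows that $T$ maps $B(g,r)$ into $B(Tg,tr)$.

Let $w$ belong to a $(\lambda t^2r/32)$-cover of $B(Tg,tr)$, and set
\[
  u=\frac{w-z}{t}\vee\lambda f_0 .
\]
This function does not depend on $f$. It suffices to show that if $f\in B(g,r)$
and $\ell(Tf,w)\le\lambda t^2r/32$, then $\ell(f,u/\int u)\le r/2$.

We have $z+tu=w\vee(z+t\lambda f_0)$ and $Tf\ge z+t\lambda f_0$. So at every
point, $z+tu$ lies between $w$ and $Tf$. Therefore
$\ell(Tf,z+tu)\le\ell(Tf,w)$. Next, $z+ts\le s/\lambda$ whenever
$s\ge\lambda f_0$. For $a,b\ge\lambda f_0$ this gives
\begin{align*}
  d(z+ta,z+tb)&=t^2\int_b^a\frac{a-s}{z+ts}\,ds\ge\lambda t^2d(a,b),\\
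  \big(\sqrt{z+ta}-\sqrt{z+tb}\big)^2
  &=\frac{t^2(a-b)^2}{(\sqrt{z+ta}+\sqrt{z+tb})^2}
  \ge\lambda t^2(\sqrt a-\sqrt b)^2 .
\end{align*}
Taking $a=f_\lambda$ and $b=u$ yields $\ell(f_\lambda,u)\le r/32$. By
Lemma~\ref{lem:smooth} and \eqref{eq:diam},
$\ell(f,u/\int u)\le r/4+r/4$. \qed

\subsection{Proof of Lemma~\ref{lem:reg}}

(i) The first inequality is immediate. For the second, let $\rho>r_n$ and
$r>\kappa(n/m)^2\rho$. Put $t=\sqrt{\kappa\rho/(4r)}<m/(2n)$.
Lemma~\ref{lem:shrink} and \eqref{eq:2mr} give $h(r)\le2ntr<mr$. Hence
$r_m\le\kappa(n/m)^2\rho$.

(ii) Apply Lemma~\ref{lem:shrink} with $t=1/2$, and then \eqref{eq:iterate}. If
$h(r)>0$, this shows that $h$ is positive somewhere in $(r/\kappa,r/2]$. Start
at $r'$ and repeat this step as long as the current radius exceeds
$\kappa\rho$.

(iii) If $r>2\rad(\cF)$ then $h(r)=0$, which gives the upper bound. For the
lower bound, let $0<\rho<\rad(\cF)\wedge\frac{\log2}{\kappa n}$. Some subset of
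$\cF$ has a finite radius $a>\rho$. For the Hellinger loss take $\cF$ itself,
and for the KL loss use Lemma~\ref{lem:cap}. Then $h>0$ on $(a,2a)$. By (ii),
some $r\in[\rho,\kappa\rho]$ has $h(r)>0$. For this $r$ we have
$h(r)\ge\log2\ge nr$, so $r_n\ge\rho$. \qed

\subsection{Proof of Lemma~\ref{lem:cover}}

\emph{A random cover.} Let $\hat f$ have risk less than $r/32$ on $S$. For
$f\in S$, let $A_f$ be the set of samples on which $D(f\|\hat f)\le r/16$.
Markov's inequality gives $\PP_f(A_f)\ge1/2$. By data processing,
\[
  nr\ge\tfrac12\log\big(1/\PP_g(A_f)\big)-\log2,
  \qquad\text{so}\qquad
  \PP_g(A_f)\ge\theta:=\tfrac14e^{-2nr}.
\]
Let $U$ be the value of $\hat f$ on a sample from $g$, conditioned on
$\bigcup_{f\in S}A_f$. Then $\PP(D(f\|U)\le r/16)\ge\theta$ for every $f\in S$.
The triangle inequality gives $H^2(U,g)\le4r$ almost surely.

\emph{Smoothing.} Put $q=(g+\EE U)/2$. By convexity $H^2(g,q)\le2r$, and so
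$H^2(U,q)\le12r$. Since $g\le2q$,
\[
  \int\frac{g^2}{q}-1=\int\frac{(g-q)^2}{q}\le(1+\sqrt2)^2H^2(g,q)\le12r .
\]
For $f\in S$, \eqref{eq:dv} with reference density $g$ now gives
\[
  D(f\|q)=D(f\|g)+\int f\log\frac gq\le2D(f\|g)+\log\int\frac{g^2}q\le14r .
\]
Let $\lambda=1/224$ and $V=(1-\lambda)U+\lambda q$. By convexity,
$\PP(D(f\|V)\le r/8)\ge\theta$ for every $f\in S$. On $\{q>0\}$, the ratio
$Z=V/q$ satisfies $Z\ge\lambda$ and $\EE Z\le2$ pointwise. Thus
$\chi=\EE(\sqrt Z-1)^2$ satisfies
\[
  0\le\chi\le3,\qquad \int q\chi=\EE H^2(V,q)\le12r .
\]
Also $D(f\|V)\le14r+\log(1/\lambda)$, so the expectations below are finite.

\emph{A Rademacher bound.} Let $V_1,\dots,V_M$ be independent copies of $V$, and
let $Z_i=V_i/q$. Let $\epsilon_i$ be independent random signs, and put
$s=1/(2\sqrt M)$. Since $D(f\|V_i)=D(f\|q)-\int f\log Z_i$, \eqref{eq:dv} gives
\[
  \max_{f\in S}\sum_i\epsilon_iD(f\|V_i)\le14r\Big|\sum_i\epsilon_i\Big|
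  +\frac1s\Big(14r+\log\int q\,e^{-s\sum_i\epsilon_i\log Z_i}\Big).
\]
For $z\ge\lambda$, comparing power series gives
\[
  \cosh(s\log z)-1\le4s^2\big(\cosh(\tfrac12\log z)-1\big)
  =\frac{2s^2(\sqrt z-1)^2}{\sqrt z}\le\frac8M(\sqrt z-1)^2 .
\]
Hence, pointwise,
$\EE e^{-s\sum_i\epsilon_i\log Z_i}\le e^{8\chi}\le1+e^{24}\chi$. By Jensen's
inequality, for an absolute constant $C_1\ge1$,
\begin{equation}\label{eq:rademacher}
  \EE\max_{f\in S}\sum_i\epsilon_iD(f\|V_i)\le C_1r\sqrt M .
\end{equation}

\emph{A deterministic cover.} Let $\phi$ equal $1$ on $(-\infty,r/8]$ and $0$ on
$[r/4,\infty)$, and be linear in between. It is $8/r$-Lipschitz. We use the
contraction principle \cite[Theorem~4.12]{LT}, in the form
$\EE\max_{x\in A}\sum_i\epsilon_i\phi(x_i)\le
\operatorname{Lip}(\phi)\,\EE\max_{x\in A}\sum_i\epsilon_ix_i$
for finite $A\subset\mathbb R^M$. Together with symmetrization and
\eqref{eq:rademacher}, it gives
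\[
  \EE\max_{f\in S}\Big[\EE\phi\big(D(f\|V)\big)
  -\frac1M\sum_i\phi\big(D(f\|V_i)\big)\Big]\le\frac{16C_1}{\sqrt M}.
\]
Take $M=\lceil(32C_1/\theta)^2\rceil$, and recall that
$\EE\phi(D(f\|V))\ge\theta$. Some realization then has
$\sum_i\phi(D(f\|V_i))>0$ for every $f\in S$. This realization is an $r/4$-cover
of $S$, and $\log M\le4nr+C_0$. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

By Lemma~\ref{lem:reg}(i), $r_{5n}>\rho/(25\kappa)$. So there is
$r>\rho/(25\kappa)$ with $h(r)\ge5nr$.

\emph{Case 1: $nr>C_0$.} Some ball $B=B(g,r)$ has
$N(r/2,B)>M:=\lfloor e^{4nr+C_0}\rfloor$. We claim that some finite $S\subset B$
has $N(r/4,S)>M$. Otherwise, each finite subset of $B$ can be colored with $M$
colors so that every color class has radius at most $r/4$. By compactness of
$\{1,\dots,M\}^B$, there is a coloring of $B$ in which every finite
monochromatic set has radius at most $r/4$. By Lemma~\ref{lem:cap}, so does
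every whole color class. This gives $N(r/2,B)\le M$, a contradiction.

Lemma~\ref{lem:cover} now gives $R_n(S)\ge r/32$. By \eqref{eq:minimax}, some
prior on $S$ has $b_n(\pi)\ge r/40$. It also has $b_0(\pi)\le r$, since
$S\subset B(g,r)$.

\emph{Case 2: $nr\le C_0$.} Apply Lemma~\ref{lem:reg}(ii) with lower endpoint
$r\wedge\frac1{8\kappa n}\ge\frac r{8\kappa C_0}$. This gives $r'\gtrsim\rho$
with $r'\le1/(8n)$ and $h(r')>0$. So some ball $B(g,r')$ has radius at least
$r'/2$. By Lemma~\ref{lem:cap}, it carries a prior with
$r'/3\le b_0(\pi)\le r'$.

By Pinsker's inequality, the laws of $X^n$ under any two members of this ball
are within total variation distance $2\sqrt{nr'/2}\le1/2$. The strong data
processing inequality (\cite{CKZ}; see also \cite[Chapter~33]{PW}) states that
$I(W;Y)\le\eta I(W;\Theta)$ for a Markov chain $W\to\Theta\to Y$, if any two
conditional laws of $Y$ given $\Theta$ are within total variation distance
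$\eta$. Applying it to $X_{n+1}\to f\to X^n$ gives
\[
  b_n(\pi)=I(f;X_{n+1})-I(X^n;X_{n+1})\ge\tfrac12b_0(\pi)\ge r'/6 .
\]
So the claim holds with $r'$ in place of $r$. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}

By Lemma~\ref{lem:rad} and \eqref{eq:hyp}, $\cF$ has finite radius, so $g_0$
exists. Put $m_k=n2^{-k}/48$. Then $\rho_k=(n/m_k)^2\rho\ge r_{m_k}$ and
$m_k\rho_k\ge1$. By \eqref{eq:2mr}, $\log|G_j|\le2m_k2^j\rho_k$. The set $G_J$
covers $\cF$ and all rounded weights are positive. So each new $g$ again has
$\sup_fD(f\|g)<\infty$, and the construction is well defined. It uses
$\sum_k(n_k-1)\le n$ observations.

Fix $f\in\cF$ and condition on the input $g$ of stage $k$. Let $j\ge0$ be the
least integer with $f\in B(g,2^j\rho_k)$. Then
$2^j\rho_k\le\rho_k+2D(f\|g)$. Choose $u\in G_j$ with $D(f\|u)\le\rho_k$. Since
$(j+1)\log2\le2^j\le m_k2^j\rho_k$, we have $\log(1/w_u)\le3m_k2^j\rho_k$.

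Next comes the standard progressive mixture bound \cite{Bar,YB}. By convexity
and the chain rule,
\[
  \EE D\Big(f\Big\|\sum_{v\in G}\hat w_vv\Big)
  \le\frac1{n_k}D\Big(f^{\otimes n_k}\Big\|\sum_{v\in G}w_vv^{\otimes n_k}\Big)
  \le D(f\|u)+\frac{\log(1/w_u)}{n_k}.
\]
Each rounded weight is at least $T\hat w_v/(T+|G|)\ge\hat w_v/(1+\rho_k)$. So
rounding adds at most $\rho_k$ to the loss. As $3m_k/n_k\le1/16$, the output
$g'$ of the stage satisfies
\[
  \EE\big[D(f\|g')\mid g\big]\le3\rho_k+\tfrac18D(f\|g).
\]
Iterating, and using $\rho_k=4^{k-1}\rho_1$,
\[
  \EE D(f\|\nu^*)\le\sum_{k=1}^L3\cdot8^{1-k}\rho_k+8^{-L}A
  \le6\rho_1+\rho\lesssim\rho .\tag*{\qed}
\]

\subsection{Proof of Theorem~\ref{thm:main}}

The lower bound is Theorem~\ref{thm:lower}. For the upper bound, assume
$r_n<\infty$. Theorem~\ref{thm:upper} with $\rho=\kappa r_n\vee1/n$ gives
$R_n\lesssim r_n+1/n$. Estimators that ignore the data give
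$R_n\le\rad(\cF)$. By Lemma~\ref{lem:reg}(iii),
\[
  R_n\lesssim r_n+\big(\rad(\cF)\wedge1/n\big)\lesssim r_n .\tag*{\qed}
\]

\subsection{Proof of Lemma~\ref{lem:mix}}

Draw $f_1,\dots,f_{2K}$ independently from $\pi$, and let
$F=\frac1{2K}\sum_if_i\in\cF$. Generate $n$ observations from $F$ by first
drawing a uniform label $i$ for each. Since $n<(K+1)(k+1)$, at most $K$ labels
occur more than $k$ times. The labels are independent of the $f_i$. So we may
condition on them and renumber, in such a way that each of $1,\dots,K$ occurs at
most $k$ times.

Now give the statistician more information: exactly $k$ observations from each
of $f_1,\dots,f_K$, together with the densities $f_{K+1},\dots,f_{2K}$
themselves. For either loss, the Bayes risk for estimating $F$ in this
experiment is at most $R_n^\ell$. Given its data, $f_1,\dots,f_K$ are
independent, and each has its own $k$-observation posterior.

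\emph{Hellinger loss.} For $i\le K$, draw $\tilde f_i$ independently from the
posterior of $f_i$. Form $\tilde F$ from $F$ by replacing these $f_i$ with
$\tilde f_i$. Then $F$ and $\tilde F$ are conditionally i.i.d., so the triangle
inequality gives $\EE H^2(F,\tilde F)\le4R_n^\He$. Put
\[
  \Delta_i=f_i-\tilde f_i,\qquad
  \Sigma=\sum_{i\le K}(f_i+\tilde f_i)+2\sum_{i>K}f_i .
\]
By \eqref{eq:tri},
$H^2(F,\tilde F)\ge\frac1{4K}\int(\sum_{i\le K}\Delta_i)^2/\Sigma$. Exchanging
$f_i$ and $\tilde f_i$ preserves the joint law and $\Sigma$, and reverses the
sign of $\Delta_i$. So the cross terms have mean zero. The sum
$\Sigma-f_1-\tilde f_1$ is independent of $(f_1,\tilde f_1)$ and has mean
$(4K-2)\bar f$. Jensen's inequality gives
\[
  4R_n^\He\ge\frac14\EE\int\frac{\Delta_1^2}{\Sigma}
  \ge\frac14\EE\int\frac{\Delta_1^2}{f_1+\tilde f_1+4K\bar f}.
\]

\emph{KL loss.} Let $q^{(i)}$ be the posterior mean of $f_i$. Put $P=2KF$ and
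$Q=\sum_{i\le K}q^{(i)}+\sum_{i>K}f_i$. The Bayes risk is
$\frac1{2K}\EE\int d(P,Q)$, and
\[
  d(P,Q)\ge P\log_+\frac P{eQ}\ge\sum_{i\le K}f_i\log_+\frac{f_i}{eQ}.
\]
The sum $Q-q^{(i)}$ is independent of $(f_i,q^{(i)})$ and has mean
$(2K-1)\bar f$. The map $y\mapsto\log_+(a/y)$ is convex and nonincreasing.
Jensen's inequality, applied to each of the $K$ terms, gives
\eqref{eq:mixKL}. \qed

\subsection{Proof of Theorem~\ref{thm:chain}}

\emph{First inequality.} We follow \cite{B06}, using the tests of Le Cam and
Birg\'e in the following form \cite{B13}. For any densities $u,v$ there is a
test between them based on $n$ observations. It selects $v$ with probability at
most $e^{-nH^2(u,v)/8}$ whenever $H(f,u)\le H(u,v)/4$, and likewise with $u$ and
$v$ exchanged.

Let $\rho=r^\He_{n/64}\vee1/n$, and let $T$ be a maximal $4\rho$-separated
subset of $\cF$. By \eqref{eq:2mr}, $|T\cap B^\He(u,x)|\le e^{nx/32}$ for all
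$u$ and $x$. In particular $T$ is finite, as $H^2\le2$. Run the test on each
pair in $T$. Let $\Gamma(u)$ be the largest $H^2(u,v)$ over those $v$ that beat
$u$, or $0$ if there are none. Let $\hat f$ minimize $\Gamma$ over $T$.

Given $f$, choose $u\in T$ with $H^2(f,u)\le4\rho$. If $\hat f\ne u$, one of the
two beats the other, so $H^2(\hat f,u)\le\Gamma(u)$. For $x\ge64\rho$, a union
bound over the shells $2^jx<H^2(u,v)\le2^{j+1}x$ gives
\[
  \PP(\Gamma(u)>x)\le\sum_{j\ge0}e^{n2^jx/16-n2^jx/8}\le2e^{-nx/16}.
\]
Hence $R_n^\He\lesssim\rho$. Also $R_n^\He\le\rad^\He(\cF)$. Parts (i) and (iii)
of Lemma~\ref{lem:reg} now give $R_n^\He\lesssim r_n^\He$.

\medskip
\emph{Second inequality.} Let $\pi$ be a prior on a ball $B^\He(g,r)$. For
$0\le k<n$ put
\begin{equation}\label{eq:vk}
  v_k=\frac{q_k+\bar f}2,\qquad
  K_k=\Big\lceil\frac n{k+1}\Big\rceil\le\frac{2n}{k+1}.
\end{equation}
By \eqref{eq:diam}, $H^2(f,v_k)\le4r$. For $L\ge4$ we have
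\[
  d(a,b)\le a\log_+\frac a{Lb}+4(\log L)(\sqrt a-\sqrt b)^2 .
\]
If $a\le Lb$, this follows from \eqref{eq:dh}. Otherwise it follows from
$d(a,b)\le a\log(a/b)$ and $a\le4(\sqrt a-\sqrt b)^2$. Take $L=4eK_k$, so that
$Lv_k\ge e(q_k+2K_k\bar f)$. Then \eqref{eq:mixKL} gives
\[
  b_k(\pi)\le\EE D(f\|v_k)\le2R_n^\KL+16r\log\frac{8en}{k+1}.
\]
Summing over $k$ and using $n!\ge(n/e)^n$, we obtain
\begin{equation}\label{eq:info}
  I(f;X^n)\le2nR_n^\KL+66nr .
\end{equation}

Now let $r>16R_n^\KL\vee1/n$, and let $\pi$ be uniform on an $r/2$-separated
subset of the ball of size $M\ge2$. Fano's inequality gives
\[
  \frac r{16}\ge R_n^\KL\ge R_n^\He\ge
  \frac r8\Big(1-\frac{I(f;X^n)+\log2}{\log M}\Big).
\]
By \eqref{eq:info}, $\log M\le133nr+2<135nr$. A maximal $r/2$-separated set is
an $r/2$-cover, so $h^\He(r)<135nr$. Thus
$r^\He_{135n}\le16R_n^\KL\vee1/n$, and Lemma~\ref{lem:reg}(i) gives
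$r_n^\He\lesssim R_n^\KL+1/n$. We also have
$r_n^\He\le2\rad^\He(\cF)\le2\rad^\KL(\cF)$. Finally,
$\rad^\KL(\cF)\wedge1/n\lesssim R_n^\KL$ by Lemma~\ref{lem:reg}(iii) and
Theorem~\ref{thm:lower}. Together these give $r_n^\He\lesssim R_n^\KL$.

\medskip
\emph{Third inequality.} Let $0<\rho<r_n^\KL$, and take $r$ and $\pi$ from
Theorem~\ref{thm:lower}. Let $\tilde f$ be a posterior draw given $X^n$. Write
$\Delta=f-\tilde f$ and $s=f+\tilde f$. For $a,s>0$,
\[
  \sum_{j\ge0}\frac1{s+2^ja}\ge\int_0^\infty\frac{dx}{s+2^xa}
  =\frac{\log(1+s/a)}{s\log2}.
\]
Apply \eqref{eq:mixH} with sample size $2^jn$, with $k=n$ and $K=2^j$. Summing
over $j$ gives
\begin{equation}\label{eq:sum}
  \EE\int\frac{\Delta^2}s\log\Big(1+\frac s{4\bar f}\Big)
  \le16\sum_{j\ge0}R^\He_{2^jn}.
\end{equation}
Fix an absolute $\lambda\le1/2$ with $\omega(\lambda)\le1/80$. Put
$f_\lambda=(1-\lambda)f+\lambda\bar f$, and define $\tilde f_\lambda$ in the
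same way. By \eqref{eq:tri},
\begin{equation}\label{eq:lam}
  \Big(\sqrt{f_\lambda}-\sqrt{\tilde f_\lambda}\Big)^2
  \le\frac{\Delta^2}{\lambda(s+\bar f)} .
\end{equation}
Also $f_\lambda/\tilde f_\lambda\le1+s/(\lambda\bar f)$. So \eqref{eq:dh} gives
\[
  d(f_\lambda,\tilde f_\lambda)
  \le\Big(2+\log\Big(1+\frac s{\lambda\bar f}\Big)\Big)
  \frac{\Delta^2}{\lambda(s+\bar f)}
  \lesssim\frac{\Delta^2}s\log\Big(1+\frac s{4\bar f}\Big).
\]
For the last step, the ratio of the two expressions is a continuous function of
$s/\bar f\in(0,\infty)$ with finite limits at both ends.

The density $\tilde f_\lambda$ is a randomized estimator based on $X^n$, and
$\EE H^2(f,\bar f)\le b_0(\pi)\le r$. By Lemma~\ref{lem:smooth},
\[
  \frac r{40}\le b_n(\pi)\le\EE D(f\|\tilde f_\lambda)
  \le8\,\EE D(f_\lambda\|\tilde f_\lambda)+\frac r{80}.
\]
With \eqref{eq:sum}, this gives $\rho\lesssim r\lesssim\sum_jR^\He_{2^jn}$. Let
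$\rho\uparrow r_n^\KL$ and apply Theorem~\ref{thm:main}. \qed

\subsection{Proof of Corollary~\ref{cor:poly}}

By Theorems~\ref{thm:main} and \ref{thm:chain}, each of the four sequences lies
between constant multiples of $R_n^\He$ and $\sum_jR^\He_{2^jn}$. Suppose one of
them is at most $A\psi_n$ for large $n$. Then
$R^\He_{2^jn}\lesssim A2^{-aj}\psi_n$, and summing proves the first claim. If
that sequence is also at least $\psi_n/A$, then for every integer $J\ge1$,
\[
  \frac{\psi_n}A\lesssim\sum_{j\ge0}R^\He_{2^jn}
  \lesssim JR_n^\He+\frac{A2^{-aJ}}{1-2^{-a}}\psi_n .
\]
For $J$ large in terms of $a$ and $A$, the last term is absorbed by the left
side. So $R_n^\He$, and hence each of the four sequences, is at least a constant
multiple of $\psi_n$. \qed

\subsection{Proof of Theorem~\ref{thm:gap}}

\emph{Part (i).} Write $\delta=R_n^\He$ and assume $r_n^\He>0$. By
Lemma~\ref{lem:reg}(i), there is $r\gtrsim r_n^\He$ with $h^\He(r)\ge203nr$. So
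some ball $B^\He(g,r)$ contains a finite $r/2$-separated set of size
$M\ge e^{203nr}$. Let $\pi$ be uniform on this set.

Suppose first that $nr<1$. The segment between two points of the set contains
densities $u,v\in\cF$ with $H^2(u,v)=r/2$. Le Cam's two-point bound gives
$\delta\gtrsim r(1-r/4)^{2n}\gtrsim r$.

Now suppose that $nr\ge1$. Let $m$ be the largest integer in $[0,n]$ with
$2048\,m\delta\le1$. We show that $m$ observations do not identify $f$. With
$v_k$ and $K_k$ as in \eqref{eq:vk}, define
\[
  \Lambda=\prod_{k<m}\frac{f(X_{k+1})}{v_k(X_{k+1})},\qquad
  E=\big\{f(X_{k+1})\le16K_kv_k(X_{k+1})\text{ for all }k<m\big\}.
\]

First we bound $\PP(E^c)$. At a point where $f>16K_kv_k$, both $q_k$ and
$\bar f$ are less than $f/(8K_k)$. By Markov's inequality, a posterior draw
$\tilde f$ given $X^k$ is at most $f/2$ there with conditional probability at
least $3/4$. When this happens, the integrand in \eqref{eq:mixH} is at least
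$f/8$. Hence $\EE\int f\one\{f>16K_kv_k\}\le256\delta$, and
$\PP(E^c)\le256m\delta\le1/8$.

Next we bound $\Lambda$ on $E$. The identity
$z^{3/2}=1+\frac32(z-1)+(\sqrt z+\frac12)(\sqrt z-1)^2$ implies, for $L\ge1$ and
$z\ge0$,
\[
  z^{3/2}\one\{z\le L\}\le1+\tfrac32(z-1)+2\sqrt L(\sqrt z-1)^2 .
\]
Take $z=f/v_k$ and $L=16K_k$, and integrate against $v_k$. Since
$H^2(f,v_k)\le4r$,
\[
  \int f\sqrt{f/v_k}\;\one\{f\le16K_kv_k\}\le1+32r\sqrt{K_k}.
\]
We have $\sum_{k<n}\sqrt{K_k}\le3n$. Successive conditioning therefore gives
$\EE[\sqrt\Lambda\,\one_E]\le e^{96nr}$. With $T=e^{200nr}$, Markov's inequality
yields $\PP(E\cap\{\Lambda>T\})\le e^{-4}$.

From now on let $\tilde f$ be a posterior draw given $X^m$. On
$\{\Lambda\le T\}$, the likelihood of $f$ is at most $T\prod_{k<m}v_k(X_{k+1})$.
The product is a probability density in $X^m$ that does not depend on $f$.
Summing over the $M$ values of $f$ gives
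$\PP(\tilde f=f,\ \Lambda\le T)\le T/M\le e^{-3}$. Combining the three bounds,
$\PP(\tilde f\ne f)\ge1/2$.

Finally, smooth $f$ and $\tilde f$ with $\bar f$ as in \eqref{eq:lam}, now with
$\lambda=1/100$. By convexity and \eqref{eq:diam}, each moves by at most
$\sqrt r/5$ in Hellinger distance. So $H^2(f_\lambda,\tilde f_\lambda)\ge r/16$
whenever $\tilde f\ne f$. Let $K=\lceil n/(m+1)\rceil$. By \eqref{eq:lam} and
\eqref{eq:mixH},
\[
  \frac r{32}\le\EE H^2(f_\lambda,\tilde f_\lambda)
  \le400K\,\EE\int\frac{(f-\tilde f)^2}{f+\tilde f+4K\bar f}\le6400K\delta .
\]
If $m=n$, then $K=1$ and $\delta\gtrsim r$. Otherwise
$K\le2n/(m+1)\le4096\,n\delta$, and $\delta^2\gtrsim r/n$. This proves (i).

\medskip
\emph{A building block.} Fix $0<\eta\le a$ and an integer $p\ge1$. Consider the
disjoint union of $\{1,\dots,p\}\times\{\pm1\}$ and the cube $\{\pm1\}^p$, with
counting measure. For a probability measure $w$ on the cube, define
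\[
  u_w(i,s)=\frac ap\,w\{\sigma:\sigma_i=s\},\qquad u_w(\sigma)=\eta\,w(\sigma).
\]
The map $w\mapsto u_w$ is affine, and $u_w$ has mass $a+\eta$. Suppose $\cF$ is
a class whose members restrict to some $u_w$ on this block. Suppose also that it
contains a subfamily in which $w$ varies freely and the density outside the
block is fixed. We record two facts.

First, let $\tau$ be the number of observations that fall in the cube. Let
$\hat w$ be their empirical law, chosen arbitrarily if $\tau=0$. We use
$(\sqrt x-\sqrt y)^2\le(x-y)^2/x$. It shows that, given $\tau\ge1$, each
coordinate marginal of $w$ is estimated with expected squared Hellinger error at
most $1/\tau$. For every $\tau\ge0$ this error is at most $2/(\tau+1)$. Since
$\tau$ is binomial, $\EE(\tau+1)^{-1}\le1\wedge1/(n\eta)$. The cube itself
contributes at most $2\eta$ to the loss. Hence
\begin{equation}\label{eq:block}
  \EE H^2(u_w,u_{\hat w})\le2\eta+2a\Big(1\wedge\frac1{n\eta}\Big).
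\end{equation}

Second, the subfamily lies in a Hellinger ball $B^\He(g,4a)$. Point masses $w$
at Hamming distance greater than $p/4$ give $H^2>a/2$. By the Varshamov--Gilbert
bound, $\log N^\He(a/8,B^\He(g,4a))\ge p/8$. The sum in \eqref{eq:iterate} has
five terms here, so $h^\He(r)\ge p/40$ for some $r\in[a/4,4a]$. Thus
\begin{equation}\label{eq:blockent}
  p\ge160na\quad\Longrightarrow\quad r_n^\He\ge a/4 .
\end{equation}

\emph{Part (ii).} Use one block, with $\eta=\sqrt{a/n}\le a$ and
$p=\lceil160na\rceil$. Put the remaining mass $1-a-\eta$ on one extra point.
Then \eqref{eq:block} gives $R_n^\He\le4\sqrt{a/n}$, and \eqref{eq:blockent}
gives $r_n^\He\ge a/4$. Also $r_n^\He\le2\rad^\He(\cF)\le8a$.

\medskip
\emph{Part (iii).} Use disjoint blocks $k=1,2,\dots$, with $a_k=2^{-k-1}$ and
$\eta_k=a_k^2$. Let each block have its own freely varying $w_k$, and put the
remaining mass on one extra point. Define the dimensions recursively. Let
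$p_1=1$, let $s_k$ be the number of points in the first $k$ blocks, and set
\[
  n_k=s_ka_{k+1}^{-4},\qquad p_{k+1}=160n_k .
\]
The class is convex. It is totally bounded in Hellinger distance, because the
blocks are finite and their masses are summable. So $h^\He$ is bounded on each
$[\rho,\infty)$, and $r_n^\He\to0$.

Let $n_k\le n<n_{k+1}$. Applying \eqref{eq:blockent} to block $k+2$ gives
$r_n^\He\ge a_{k+2}/4$. Estimate the first $k$ blocks by empirical frequencies,
which costs at most $1/n$ per point. Estimate the other blocks as in
\eqref{eq:block}, and normalize using \eqref{eq:normalize}. This gives
\[
  R_n^\He\lesssim\frac{s_k}n
  +\sum_{l>k}\Big(a_l^2+a_l\wedge\frac1{na_l}\Big)
  \lesssim a_{k+1}^2+n^{-1/2}\lesssim a_{k+1}^2\lesssim(r_n^\He)^2 .
  \tag*{\qed}
\]

\section{Proofs of Section~\ref{sec:examples}}

\subsection{Formal justification for Example~\ref{ex:bounded}}

For $f,g\in\cF$,
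\[
  \|f-g\|_2^2/(4\beta)\le H^2(f,g)\le D(f\|g)\le\|f-g\|_2^2/\alpha .
\]
In the $L_2$ or Hellinger metric, an estimator can be replaced by an
approximately nearest member of $\cF$, at the cost of a constant factor. So the
three risks have the same order.

By \eqref{eq:diam}, a KL ball of radius $r$ has $L_2$ diameter at most
$4\sqrt{\beta r}$. A maximal $L_2$ packing at distance $\sqrt{\alpha r/2}$ is a
KL $r/2$-cover. For $c^2\ge32\beta/\alpha$ it follows that
$h^\KL(r)\le\log M^{\mathsf{loc}}(4\sqrt{\beta r},c)$. Hence
$r^\KL_{16\beta n}\le\varepsilon^{*2}/(16\beta)$.

Conversely, an $L_2$ ball of radius $\varepsilon$ in $\cF$ lies in a KL ball of
radius $\varepsilon^2/\alpha$. A KL ball of radius $\varepsilon^2/(16\beta c^2)$
contains at most one point of an $\varepsilon/c$-packing. Let $m=\alpha n/4$ and
$\varepsilon^2>16\beta c^2r_m^\KL$. Then \eqref{eq:2mr} gives
$\log M^{\mathsf{loc}}(\varepsilon,c)\le n\varepsilon^2/2$. Hence
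$\varepsilon^{*2}\le16\beta c^2r^\KL_{\alpha n/4}$. Lemma~\ref{lem:reg}(i) now
gives $r_n^\KL\asymp\varepsilon^{*2}$. The minimum with the squared diameter in
\cite{SN} affects only constants, since $\varepsilon^*$ is at most $c$ times the
diameter. \qed

\subsection{Formal justification for Example~\ref{ex:global}}

Suppose $c_1r^{-1/\gamma}\le\log N^\He(r,\cF)\le c_2r^{-1/\gamma}$ for small
$r$. Since $h^\He(r)\le\log N^\He(r/2,\cF)$, we get
$r_n^\He\lesssim n^{-\gamma/(1+\gamma)}$ for large $n$. Next fix $J$ with
$c_12^{J/\gamma}\ge2c_2$. By \eqref{eq:iterate}, for small $r$,
\[
  \sum_{j<J}h^\He(2^{-j}r)\ge\log N^\He(2^{-J}r,\cF)-\log N^\He(r,\cF)
  \ge c_2r^{-1/\gamma}.
\]
Choose $r$ so that $c_2r^{-1/\gamma}=Jnr$. Then one term of the sum is at least
$nr$, so $r_n^\He\ge2^{-J}r\gtrsim n^{-\gamma/(1+\gamma)}$. Apply
Corollary~\ref{cor:poly}. \qed

\subsection{Formal justification for Example~\ref{ex:bv}}

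The $L_1$ entropy of this class at scale $r$ is $O(1/r)$ \cite{BS}, and
$H^2(f,g)\le\|f-g\|_1$. So $\log N^\He(r,\cF)\lesssim1/r$.

For the reverse bound, split $[1/2,1]$ into $k$ pairs of cells of length
$1/(4k)$. In each pair, give the density the value $1/(4k)$ on one cell and $0$
on the other. Make it constant on $[0,1/2)$. These $2^k$ densities belong to
$\cF$, and each pair of cells on which two of them differ contributes $1/(8k^2)$
to $H^2$. The Varshamov--Gilbert bound gives
$\log N^\He(1/(128k),\cF)\ge k/8$. So Example~\ref{ex:global} applies with
$\gamma=1$. \qed

\subsection{Formal justification for Example~\ref{ex:mix}}

The first claim is Corollary~\ref{cor:poly} with $\psi_n=(\log n)^b/n$. For the
convex hull of $k$ densities, \cite{CLMQZ} show that every Hellinger ball
centered in the class can be covered by $e^{O(k)}$ balls of half its radius in
the metric $H$. By \eqref{eq:diam}, a bounded number of such halvings gives
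$h^\He(r)\lesssim k$ for all $r$. Hence $R_n^\He\lesssim1\wedge k/n$, and
Theorem~\ref{thm:chain} gives
\[
  R_n^\KL\lesssim\sum_{j\ge0}\Big(1\wedge\frac k{2^jn}\Big)\lesssim\log(1+k/n).
  \tag*{\qed}
\]

\subsection{Formal justification for Example~\ref{ex:l2}}

Fix $k\ge2$. Let the values on the cells of $I_k$ range over $\{0,2^{-k}\}$,
adjust the value on $I_1$ to keep total mass one, and set the density to zero
elsewhere. Any two such densities are within squared $L_2$ distance
$2\cdot8^{-k}$. By the Varshamov--Gilbert bound, at least $\exp(8^k/8)$ of them
are at pairwise squared distance greater than $8^{-k}/4$. For $c\ge3$ this gives
$\varepsilon^{*2}\ge2\cdot8^{-k}$ whenever $64^k\ge16n$. Hence
$\varepsilon^{*2}\gtrsim n^{-1/2}$.

On $I_k$, the histogram has squared $L_2$ risk at most $4^k/n$. For $k\ge2$, the
zero estimate has risk at most $8^{-k}$. Use the histogram on $I_1$ and the
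better of the two on each other interval, and project onto $\cF$. The risk is at
most $4/n+\sum_{k\ge2}(4^k/n\wedge8^{-k})\lesssim n^{-3/5}$. \qed

\end{document}
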